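\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\p}{\partial}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\Cb}{C_b^\infty}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{On the K\"ahler-Ricci flow from a complete metric\\ with bounded Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a connected complete K\"ahler manifold of complex dimension $n$. We identify a K\"ahler metric with its K\"ahler form. This paper is about the existence problem for the K\"ahler-Ricci flow
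\begin{equation}\label{krf}
\frac{\p\omega(t)}{\p t}=-\Ric(\omega(t)).
\end{equation}
If $M$ is compact, the solution starting at $\omega$ exists on $[0,T)$ as soon as some volume form $\Omega$ satisfies $\Ric(\Omega):=-\ddb\log\Omega\le T^{-1}\omega$ (\cite{Cao}, \cite{TZ}). The sectional curvature of $\omega$ plays no role. This is what allowed Chen, Tian and Zhang \cite{CTZ} to start the flow from non-smooth potentials, and their weak flow was developed much further in \cite{SoT}, \cite{GZ}, \cite{DL}.

If $M$ is not compact, the basic existence theorem of Shi \cite{Shi} needs a bound on the full curvature tensor. Under the same bound, Lott and Zhang \cite{LZ} found the analogue of the criterion above. Our first result says that a bound on the Ricci curvature is enough. The hypothesis is that there are a smooth volume form $\Omega$ and constants $K\ge0$, $A>0$, $T\in(0,\infty]$ with
\begin{equation}\label{hyp}
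\Omega\le\omega^n\le e^K\Omega,\qquad -A\,\omega\le\Ric(\Omega)\le T^{-1}\omega .
\end{equation}

\begin{theo}\label{main}
Let $(M,\omega)$ be a complete K\"ahler manifold satisfying (\ref{hyp}). Then (\ref{krf}) has a smooth solution on $M\times[0,T)$ with $\omega(0)=\omega$ such that every $\omega(t)$ is complete. In particular, every complete K\"ahler metric with $-A\omega\le\Ric(\omega)\le A\omega$ is the initial metric of a complete K\"ahler-Ricci flow on $[0,1/A)$.
\end{theo}

Nothing is assumed about the sectional curvature, the volume of balls or the function theory of $M$. The product $\mathbb{CP}^1\times\mathbb C^{n-1}$ shows that the time is sharp.

Flows with unbounded initial curvature have been studied by many authors. For $n=1$ there is a complete theory \cite{GT}. In higher dimensions, the results known to us keep some further control of the curvature tensor of the initial metric or of a reference metric. Examples are a lower bound for the bisectional curvature (\cite{CLT}, \cite{LT}, \cite{HLT}), an upper bound for the holomorphic sectional curvature \cite{HLTT}, and an integral curvature bound together with a Sobolev inequality \cite{Xu}.\\

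Cheng and Yau \cite{CY} deformed complete K\"ahler metrics of bounded geometry and uniformly negative Ricci curvature into complete K\"ahler-Einstein metrics. There are proofs by the flow, for metrics of bounded curvature, in \cite{Chau} and \cite{LZ}; see also \cite{WY}. We can now dispense with the bounded geometry.

\begin{cor}\label{ke}
A complex manifold carries a complete K\"ahler-Einstein metric of negative scalar curvature if and only if it carries a complete K\"ahler metric whose Ricci curvature lies between two negative constants. More precisely, if (\ref{hyp}) holds and $\Ric(\Omega)\le-A^{-1}\omega$, then $t^{-1}\omega(t)$ converges smoothly on compact sets, as $t\to\infty$, to a complete metric with $\Ric(\omega_{KE})=-\omega_{KE}$.
\end{cor}

Our second aim is to construct the weak flow of \cite{CTZ} on these manifolds. Put $\chi=-\Ric(\Omega)$ and $\theta_t=\omega+t\chi$. Then $\omega(t)=\theta_t+\ddb\varphi$ solves (\ref{krf}) whenever
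\begin{equation}\label{maf}
\frac{\p\varphi}{\p t}=\log\frac{(\theta_t+\ddb\varphi)^n}{\Omega},\qquad\theta_t+\ddb\varphi>0 .
\end{equation}

\begin{theo}\label{weak}
Let $(M,\omega)$ be a complete K\"ahler manifold satisfying (\ref{hyp}), and let $\varphi_0$ be any bounded $\omega$-plurisubharmonic function. There is a unique smooth solution of (\ref{maf}) on $M\times(0,T)$ which is bounded on $M\times(0,T']$ for every $T'<T$ and converges to $\varphi_0$ in $L^1_{loc}$ as $t\to0$. It is complete for all $t>0$. In fact, for $0<t\le T'$,
\begin{equation}\label{est}
C^{-1}t^n\,\omega^n\le\omega(t)^n\le e^{C/t}\omega^n,\qquad d_\omega\le C_t\,(1+d_{\omega(t)}),
\end{equation}
where $C$ depends only on $n,K,A,T,T'$ and $\sup|\varphi_0|$, and $C_t$ depends in addition on $t$.
\end{theo}

The obstacle to all these results is the lack of cut-off functions. To localize a Monge-Amp\`ere equation one needs a bound on the complex Hessian of the cut-off. A lower Ricci bound is known to give a bound on its Laplacian \cite{CC}, but Hessian comparison requires a bound on the bisectional curvature. It turns out that in the K\"ahler case the Ricci curvature controls the complex Hessian of a suitable cut-off, from either side.

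\begin{theo}\label{cut}
Let $(M,\omega)$ be a complete K\"ahler manifold with $\Ric(\omega)\ge-A\omega$, or more generally with $\Omega\le\omega^n\le e^K\Omega$ and $\Ric(\Omega)\ge-A\omega$. For every $\delta\in(0,1)$ there is $R=R(n,K,A,\delta)$ with the following property. For every compact set $\Gamma\subset M$ there are smooth functions $\eta,\eta^+,\eta^-$, supported in the $R$-neighborhood of $\Gamma$, such that $0\le\eta\le1$, $\eta=1$ on $\Gamma$, $|\nabla\eta|_\omega\le1$, and
\[
|\eta^\pm-\eta|\le\delta,\qquad\ddb\eta^+\le\delta\omega,\qquad\ddb\eta^-\ge-\delta\omega .
\]
\end{theo}

The functions $\eta^\pm$ are potentials of a twisted K\"ahler-Ricci flow on a bounded domain, whose speed is multiplied by a factor $f^2$ vanishing at the boundary. Such a degenerate change of time goes back to D. Yang's local Ricci flow \cite{Yang}. The new point is that $f$ is not fixed. It solves the heat equation of the evolving metric, and as a result only the Ricci curvature appears in the estimates. A different coupling of the K\"ahler-Ricci flow with a heat equation was introduced in \cite{LYZ}. Our estimates are modelled on Perelman's gradient bound for the Ricci potential \cite{SeT} and on the bound of Bamler and Zhang \cite{BZ} for the Laplacian of a solution of the heat equation.

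The paper is arranged as follows. Section 2 proves Theorem \ref{cut}. In Section 3 we use the cut-off functions to localize the K\"ahler-Ricci flow and to solve it for smooth initial data. In Section 4 we derive estimates which depend only on a bound for the potential, and Theorems \ref{main} and \ref{weak} follow. The corollary is proved in Section 5.

\section{Cut-off functions}

\subsection{Preliminaries}\label{prelim}

For a K\"ahler metric $g$ and real functions $u,v$ we write $\Delta u=g^{i\bar j}u_{i\bar j}$, $\<\nabla u,\nabla v\>={\rm Re}\,g^{i\bar j}u_iv_{\bar j}$ and $|\nabla^2u|^2=|u_{ij}|^2+|u_{i\bar j}|^2$. Norms without a subscript refer to the evolving metric $g$. Throughout the paper
\[
\tau=\tr_g\,\omega,\qquad\text{so that}\qquad\omega\le\tau g .
\]

Let $g(t)$ be a family of K\"ahler metrics, let $a>0$ be a function, and put $\Box=\p_t-a\Delta$. Suppose that $\p_tg+a\,\Ric(g)\ge-\cE g$ for a function $\cE\ge0$. The Bochner formula gives
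\[
\Box|\nabla u|^2\le2\<\nabla\Box u,\nabla u\>+2\Delta u\,\<\nabla a,\nabla u\>-a|\nabla^2u|^2+\cE|\nabla u|^2 ,
\]
and therefore
\begin{equation}\label{boch}
\Box|\nabla u|^2\le2\<\nabla\Box u,\nabla u\>-\frac a2|\nabla^2u|^2+\Big(\cE+2n\frac{|\nabla a|^2}{a}\Big)|\nabla u|^2 .
\end{equation}
At points where the bisectional curvature of $\omega$ is at most $B\ge0$, the Chern-Lu inequality gives
\begin{equation}\label{schw}
\Box\log\tau\le\cE+Ba\tau .
\end{equation}

Let $D\Subset M$ be an open set with smooth boundary, and let $\rho$ be a defining function. That is, $\rho$ is smooth on $\bar D$, positive in $D$, and vanishes simply on $\p D$. The Hermitian metric $\rho^{-2}\omega$ on $D$ is complete and has bounded geometry. Good charts for it are obtained by dilating a coordinate ball of radius comparable to $\rho(x)$ about $x\in D$ to unit size. We call them the rescaled charts. Let $\Cb$ be the space of functions whose derivatives of each order are uniformly bounded in these charts. For functions of $(x,t)$ we include time derivatives, on compact time intervals.

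If $g$ is uniformly equivalent to $\omega$ and $a$ is comparable to $\rho^2$, then $\Box$ is uniformly parabolic in the rescaled charts. Moreover, the exhaustion function $-\log\rho$ has bounded derivatives there. Hence the maximum principle holds on $D$ for bounded functions, and we use it without comment.

For higher order estimates we use a theorem of Y. Wang \cite{Wang}. If $u$ is smooth and plurisubharmonic on the unit ball, then bounds on $|u|$, on the Euclidean Laplacian of $u$ and on $\|\log\det u_{i\bar j}\|_{C^\alpha}$ give an interior $C^{2,\beta}$ bound for every $\beta<\alpha$. We apply it in the rescaled charts to local potentials divided by $\rho(x)^2$, and interpolate with a bound on the time derivative. This gives the following statement.
\begin{itemize}
\item[(R)] Let $g=\vartheta_t+\ddb\varphi$ be uniformly equivalent to $\omega$ on $D$, where $\vartheta_t$ is a smooth family of K\"ahler forms on $M$ and $|\varphi|+|\p_t\varphi|\le C\rho^2$. If $\log(g^n/\Omega)$ is uniformly H\"older continuous in space in the rescaled charts, then $g$ is uniformly H\"older continuous there in space and time.
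\end{itemize}

\subsection{A coupled flow}

Theorem \ref{cut} is a consequence of the following local statement.

\begin{prop}\label{local}
Suppose that $\Omega\le\omega^n\le e^K\Omega$ and $\Ric(\Omega)\ge-A\omega$ on $\bar D$. For every $\delta\in(0,1)$ there is $\eps=\eps(n,K,A,\delta)>0$ such that, if $\rho\le2$ and $|\nabla\rho|_\omega\le\eps$, then there are $\zeta^\pm\in\rho^2\Cb$ with
\[
|\zeta^\pm-\rho^2|\le\delta\rho^2,\qquad\ddb\zeta^+\le\delta\omega,\qquad\ddb\zeta^-\ge-\delta\omega .
\]
\end{prop}

After scaling $\omega$ and $\Omega$ we may assume that $A=1$. Define $f_0\ge0$ by $1-e^{-f_0^2}=\rho^2/8$. Then $f_0$ is again a defining function, $f_0\le\rho/2\le1$, and $|\nabla f_0|_\omega\le\eps$. Fix a real number $N$. On $D\times[0,1]$ we consider the system
\begin{equation}\label{sys}
\p_t\varphi=f^2U,\qquad\p_tf=f^2\Delta f,\qquad\varphi(0)=0,\quad f(0)=f_0,
\end{equation}
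where
\[
g=\omega+\ddb\varphi,\qquad U=\log\frac{g^n}{\Omega}-\varphi+N .
\]
In this subsection $a=f^2$.

We look for solutions with $\varphi/\rho^2$ and $\log(f/\rho)$ in $\Cb$ and with $g$ uniformly equivalent to $\omega$. In terms of these two unknowns, the coefficients of (\ref{sys}) are bounded with all derivatives in the rescaled charts. The first equation contains no derivative of $f$, so the principal part of the linearization is triangular, with $\Box$ in both diagonal entries. Schauder theory and the inverse function theorem therefore give a solution for a short time. By the maximum principle, $0<f\le1$.

The quantities to be estimated are
\[
Q=|\nabla f|^2,\qquad P=a|\nabla U|^2,\qquad Z=f\Delta f=\p_t\log f .
\]
Each is bounded on $D$ as long as the solution exists. Until the end of this subsection, the positive constants $c,C,C_i$ depend only on $n,K,N$.

\begin{lem}\label{boot}
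Let $\Lambda\ge1$ and $\eps\le1/\Lambda$. Suppose that on $D\times[0,t_*]$, where $t_*\le1$,
\begin{equation}\label{ass}
tP\le\Lambda,\qquad tZ^2\le1,\qquad Q\le1/\Lambda .
\end{equation}
Then on the same set
\begin{equation}\label{imp}
|U|\le C,\qquad tP\le C,\qquad tZ^2\le C/\Lambda,\qquad Q\le C/\Lambda^2 .
\end{equation}
\end{lem}

\begin{proof}
Put
\[
H=a|\nabla^2f|^2,\qquad J=a^2|\nabla^2U|^2,\qquad I=a|\nabla Z|^2 .
\]
Note that $Z^2\le nH$ and $\sqrt{QP}\le t^{-1/2}$. We have $\p_tg=a\,\ddb U+\Theta$, where
\[
\Theta=U\,\ddb a+\sqrt{-1}\,(\p a\wedge\bar\p U+\p U\wedge\bar\p a).
\]
Since $\p_tU=\tr_g\,\p_tg-aU$, it follows that
\begin{equation}\label{eqU}
\Box U=(2Z+2Q-a)U+4f\<\nabla f,\nabla U\> .
\end{equation}
The coefficient of $U$ is at most $2t^{-1/2}+2$, which is integrable in $t$. Hence $|U|\le C$, and so $|\Theta|\le C(\sqrt H+t^{-1/2})$.

Next,
\[
\Ric(g)=\Ric(\Omega)-\ddb(U+\varphi)\ge-g-\ddb U .
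\]
Thus the Hessian of $U$ cancels in $\p_tg+a\,\Ric(g)\ge\Theta-g$. Therefore (\ref{boch}) and (\ref{schw}) hold with
\[
\cE=C(\sqrt H+t^{-1/2}),\qquad|\nabla a|^2/a=4Q\le4 .
\]

\noindent{\bf Claim 1:} The function $\tilde Q=e^{-C\sqrt t}Q$ satisfies $\Box\tilde Q\le-cH$ for a suitable $C$.

Indeed, $\Box f=0$ and $Q\le1$, so (\ref{boch}) gives
\[
\Box Q\le-\tfrac12H+C(\sqrt H+t^{-1/2})Q\le-\tfrac14H+Ct^{-1/2}Q .
\]

\noindent{\bf Claim 2:} $\ \Box(tZ^2)\le-tI+CH+C\sqrt{tJH}$.

Differentiating the equation for $f$ in $t$, and using $\p_tf=fZ$, we get $\Box(fZ)=2fZ^2-a\<\p_tg,\ddb f\>$. This means that
\[
\Box Z=2Z^2-f\<\p_tg,\ddb f\>+2f\<\nabla f,\nabla Z\> ,
\]
and so
\[
|\Box Z|\le C\big(H+\sqrt{JH}+t^{-1/2}\sqrt H+\sqrt I\,\big).
\]
Insert this in $\Box(tZ^2)=Z^2-2tI+2tZ\,\Box Z$. For the first two terms use $t|Z|\le\sqrt t$. For the last two use $Z^2\le nH$ and $Ct|Z|\sqrt I\le tI+C^2Z^2$. The claim follows.\\

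\noindent{\bf Claim 3:} $\ \Box(tP)\le-\frac t4J+tI+C_1(1+P)+\Lambda^2H$.

Differentiating (\ref{eqU}) in space and using $Q\le1$, we find
\[
f\,|\nabla\Box U|\le C\Big(\sqrt I+\sqrt J+(1+\sqrt H)(1+\sqrt P)\Big).
\]
Also $\Box a=-2aQ\le0$ and $a\,|\nabla a|\,\big|\nabla|\nabla U|^2\big|\le C\sqrt{PJ}$. By the product rule and (\ref{boch}),
\begin{align*}
\Box P&\le-\tfrac12J+2\sqrt P\,f|\nabla\Box U|+C(\sqrt H+t^{-1/2})P+C\sqrt{PJ}\\
&\le-\tfrac14J+I+C(1+P)(\sqrt H+t^{-1/2}).
\end{align*}
Since $Ct(1+P)\sqrt H\le2C\Lambda\sqrt H\le\Lambda^2H+C^2$, the claim follows.\\

Finally, (\ref{eqU}) gives $\Box U^2\le-2P+Ct^{-1/2}$. Consider
\[
W=tP+C_1U^2+\Lambda\,tZ^2+C_2\Lambda^2\tilde Q .
\]
In $\Box W$ the terms containing $I$ have a nonpositive sum, and so do the terms containing $P$. We also have $C\Lambda\sqrt{tJH}\le\frac t4J+C^2\Lambda^2H$. So if $C_2$ is large, then $\Box W\le Ct^{-1/2}$. Since $\eps\le1/\Lambda$, we have $W\le C$ at $t=0$. Hence $W\le C$ on $D\times[0,t_*]$, which is (\ref{imp}).
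\end{proof}

For large $\Lambda$ the bounds (\ref{imp}) strictly improve (\ref{ass}). By continuity, both hold as long as the solution exists.

\begin{lem}
If $\Lambda$ is large and $\eps\le1/\Lambda$, the solution of (\ref{sys}) exists on $D\times[0,1]$.
\end{lem}

\begin{proof}
The bounds in this proof are allowed to depend on $D$. Let $B\ge0$ bound the bisectional curvature of $\omega$ on $\bar D$. We have $\Box\varphi=a(U-n+\tau)$. By (\ref{schw}) and Claim 1,
\[
\Box(\log\tau-B\varphi+\tilde Q)\le C(1+B)t^{-1/2}.
\]
So $\tau$ is bounded. Since $U$ and $\varphi$ are bounded, so is $g^n/\omega^n$. Thus $g$ stays uniformly equivalent to $\omega$. The bound on $Z$ gives $|\log(f/f_0)|\le2$, whence $|\varphi|+|\p_t\varphi|\le C\rho^2$.

Away from $t=0$, the functions $U$, $\varphi$ and $\log f$ are uniformly Lipschitz in space in the rescaled charts, and $\log f$ is Lipschitz in time. By (R), the operator $\Box$ has H\"older coefficients. Now apply the Schauder estimates alternately to the equation for $f$ and to the spatial derivatives of the equation for $\varphi$. Each round gains one derivative. Hence the unknowns stay bounded in $\Cb$, and the solution can be continued up to $t=1$.
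\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
By (\ref{eqU}) and (\ref{imp}), $|\Box U+aU|\le C(\Lambda t)^{-1/2}$. The function $U_0=Ne^{-ta}$ satisfies
\[
|\Box U_0+aU_0|=|U_0|\,\big|t\,\Box a+t^2a|\nabla a|^2\big|\le CQ .
\]
At $t=0$ we have $|U-U_0|\le K$. So the maximum principle gives $|U-U_0|\le K+C\Lambda^{-1/2}$. The bound on $Z$ gives $|a/f_0^2-1|\le C\Lambda^{-1/2}$. Therefore, if $\Lambda=\Lambda(n,K,N)$ is large enough,
\[
\big|\p_t\varphi-Nf_0^2e^{-tf_0^2}\big|\le(K+1)f_0^2 .
\]
The right hand side does not depend on $N$. Integrating over $[0,1]$, we see that $\zeta=8\varphi(1)/N$ satisfies
\[
|\zeta-\rho^2|\le\frac{2(K+1)}{|N|}\rho^2,\qquad\omega+\frac N8\,\ddb\zeta>0 .
\]
The choice $N=8(K+1)/\delta$ gives $\zeta^-$, and the choice $N=-8(K+1)/\delta$ gives $\zeta^+$.
\end{proof}

Fix a smooth nondecreasing function $b$ on $[0,\infty)$ with $b(x)=x$ for $x\le1/2$ and $b(x)=1$ for $x\ge1$.

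\begin{proof}[Proof of Theorem \ref{cut}]
Smoothing the distance function gives a smooth proper function $r$ with $|r-d_\omega(\cdot,\Gamma)|\le1$ and $|\nabla r|_\omega\le1$. For small $\eps=\eps(n,K,A,\delta)$, choose a regular value $R_0\in[2+1/\eps,3+1/\eps]$ of $r$. Apply Proposition \ref{local}, with $\delta/2$ in place of $\delta$, to
\begin{equation}\label{dom}
D=\{r<R_0\},\qquad\rho=b\big(\eps(R_0-r)\big).
\end{equation}
When extended by zero, the functions $\rho^2$ and $\zeta^\pm$ are of class $C^{1,1}$ on $M$, and the Hessian inequalities hold almost everywhere. Smooth them near $\p D$ by convolution in charts and a partition of unity. This changes the functions in $C^1$, and the one-sided Hessian bounds, by as little as we please. We obtain $\eta$ and $\eta^\pm$.
\end{proof}

\section{Solutions with smooth initial data}

From now on $(M,\omega)$ is complete and satisfies (\ref{hyp}). Let $g(t)$ be a family of K\"ahler metrics and let $\Gamma$ be compact. A {\it $K_0$-cut-off for $\Gamma$} is a smooth function $w(x,t)$ such that
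\[
|w|+|\nabla w|+|(\p_t-\Delta)w|\le K_0,
\]
\[
w\ge\tfrac34\ \text{ on }\Gamma,\qquad w\le\tfrac14\ \text{ where }d_\omega(\cdot,\Gamma)\ge K_0 .
\]
We say that $g(t)$ {\it has $K_0$-cut-offs} if there is one for every compact $\Gamma$. In that case, taking $\Gamma$ to be a point, we see that a path whose end points are at $\omega$-distance at least $K_0$ has $g(t)$-length at least $c(K_0)>0$. Subdividing a general path gives
\begin{equation}\label{dist}
d_\omega\le C(K_0)\,(1+d_{g(t)}).
\end{equation}
So bounded sets of $g(t)$ are relatively compact, and $g(t)$ is complete.

The goal of this section is the following.

\begin{prop}\label{smooth}
For every $T'<T$ there is a smooth solution of (\ref{krf}) on $M\times[0,T']$ with $\omega(0)=\omega$, such that $\log(\omega(t)^n/\Omega)$ is bounded and $\omega(t)$ has $K_0$-cut-offs for some $K_0$.
\end{prop}

\subsection{The localized flow}

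Put $\kappa=1/T\ge0$. It suffices to prove the same statement for the normalized flow
\begin{equation}\label{nkrf}
\p_tg=-\Ric(g)+\kappa g,\qquad g(0)=\omega,
\end{equation}
on an arbitrary finite interval $[0,S]$. Indeed, if $\kappa>0$, then the family $(1-\kappa t)\,g(-\kappa^{-1}\log(1-\kappa t))$ solves (\ref{krf}).

Define forms $\vartheta_t$ by $\p_t\vartheta=\chi+\kappa\vartheta$ and $\vartheta_0=\omega$. Then $\p_t\vartheta=e^{\kappa t}(\chi+\kappa\omega)$, so (\ref{hyp}) gives
\[
0\le\p_t\vartheta\le C\omega,\qquad\omega\le\vartheta_t\le C\omega .
\]
In this subsection the constants $c,C,C_i$ depend only on $n,K,A,\kappa,S$. The number $\delta>0$ will be taken small in terms of these constants.

We use the domains (\ref{dom}), where $r$ is a smoothed distance from a fixed point, $\eps$ is small in terms of $n,K,A,\delta$, and $R_0$ is a large regular value of $r$. We may assume $|\nabla\rho|_\omega\le\delta/2$. Let $\zeta^+$ be given by Proposition \ref{local}. We also need a version of $\zeta^-$ which is constant in the interior.

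\begin{lem}
There is $a\in\rho^2\Cb$ such that $|a-\rho^2|\le6\delta\rho^2$, $\ddb a\ge-\delta\omega$, and $a=1$ where $r\le R_0-4/\eps$.
\end{lem}

\begin{proof}
Write $x=\eps(R_0-r)$. Fix a smooth function $\mu(x)$ with values in $[-1,1]$, equal to $1$ for $x\le3$ and to $-1$ for $x\ge4$. Apply Proposition \ref{local} to the defining function $\rho\sqrt{1+3\delta\mu}$. The resulting $\zeta^-$ is at least $1+\delta$ for $1\le x\le3$, and at most $1-\delta$ for $x\ge4$. Let $\max_\delta$ be a regularized maximum which exceeds $\max$ by at most $\delta$, and equals $\max$ when its arguments differ by at least $\delta$. Put $a=\zeta^-$ for $x<3$ and $a=\max_\delta(\zeta^-,1)$ for $x>1$. The two definitions agree on the overlap, and $a$ has the stated properties.
\end{proof}

With this time-independent function $a$, let $\Box=\p_t-a\Delta$, and consider on $D$ the scalar equation
\begin{equation}\label{loc}
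\p_t\varphi=aG,\qquad G=\log\frac{g^n}{\Omega}+\kappa\varphi,\qquad g=\vartheta_t+\ddb\varphi,\qquad\varphi(0)=0 .
\end{equation}
It is uniformly parabolic in the rescaled charts, so it has a solution $\varphi\in\rho^2\Cb$ for a short time. We have $\Ric(g)=-\p_t\vartheta+\kappa g-\ddb G$, and hence
\begin{equation}\label{super}
\p_tg+a\,\Ric(g)=\kappa ag+(1-a)\p_t\vartheta+G\,\ddb a+\sqrt{-1}\,(\p a\wedge\bar\p G+\p G\wedge\bar\p a).
\end{equation}
In particular, $g$ solves (\ref{nkrf}) on $\{r<R_0-4/\eps\}$.

\begin{lem}\label{c0}
We have $0\le G\le C$ and $0\le\varphi\le Ca$.
\end{lem}

\begin{proof}
The function $h=\p_t\varphi=aG$ satisfies $\Box h=a\,\tr_g\,\p_t\vartheta+\kappa ah$, and $0\le h\le Ka$ at $t=0$. So $h\ge0$ and $\varphi\ge0$. Next,
\begin{equation}\label{boxphi}
\Box\varphi=h+a(\tr_g\vartheta_t-n)\ge h+a(\tau-n).
\end{equation}
Hence, for $C_1$ large, $v_1=h-C_1\varphi$ satisfies $\Box v_1\le Ca-a\tau$. On the other hand $\Box\zeta^+\ge-\delta a\tau$, and $\zeta^+$ is comparable to $a$. So for $C_2$ large, and then $\delta$ small, the function $v_1-C_2(1+t)\zeta^+$ is a subsolution which is nonpositive at $t=0$. It follows that $\p_t\varphi\le C_1\varphi+Ca$. Integration in $t$ finishes the proof.
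\end{proof}

The next lemma is the main estimate of this section. The error terms in (\ref{super}) are not bounded pointwise, but they can be absorbed by a function of small oscillation.

\begin{lem}\label{grad}
If $\delta$ is small, the solution of (\ref{loc}) exists on $D\times[0,S]$. Moreover, every solution $u\in\rho\,\Cb$ of $\Box u=0$ satisfies
\begin{equation}\label{lip}
|\nabla u|^2\le3\sup_D|\nabla u(0)|^2_\omega .
\end{equation}
\end{lem}

\begin{proof}
Let $f\in\rho\,\Cb$ solve $\Box f=0$ with $f(0)=\rho$. We first work on a time interval $[0,t_*]$ on which $|\nabla f|\le\delta$. Put $m=f^2$, so that $-2\delta^2a\le\Box m\le0$.\\

\noindent{\bf Claim 1:} $\ |m-a|\le C\delta a$.

We use (\ref{boxphi}), together with $\Box\zeta^+\ge-\delta a\tau$ and $\Box a\le\delta a\tau$. If $C_3$ is large and $C_3(1+S)\delta\le1$, these show that
\[
m-\big(1+C_3\delta(1+t)\big)\zeta^+-2\delta\varphi\qquad\text{and}\qquad\big(1-C_3\delta(1+t)\big)a-\delta\varphi-m
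\]
are subsolutions which are nonpositive at $t=0$. The claim follows from Lemma \ref{c0}.\\

Let $v_1$ be as in the proof of Lemma \ref{c0}, and put $v_2=-\varphi$ and $v_3=\delta^{-1}(a-m)-2\varphi$. All three functions satisfy
\[
|v_i|\le Ca,\qquad\Box v_i\le Ca-a\tau .
\]
Define
\[
\Sigma=1+\tau+\frac1a\sum_{i=1}^3|\nabla v_i|^2 .
\]

\noindent{\bf Claim 2:} There is a function $W$ with $|W|\le C$ and $\Box W\le-\Sigma$.

By Claim 1, $m$ is comparable to $a$. So $y=v_i/m$ is bounded, and $|\nabla m|\le C\delta\sqrt a$. We compute
\[
\Box y=\frac{\Box v_i-y\,\Box m}{m}+\frac{2a}{m}\<\nabla m,\nabla y\>\le C-c\tau+C\sqrt a\,|\nabla y| .
\]
Therefore
\[
\Box e^y=e^y(\Box y-a|\nabla y|^2)\le C-c(\tau+a|\nabla y|^2).
\]
Also $|\nabla v_i|^2/a\le C(1+a|\nabla y|^2)$. So we can take for $W$ a large multiple of $\sum_ie^{v_i/m}-Ct$.\\

Now $a=\delta(v_3-2v_2)+m$ and $aG=v_1-C_1v_2$. Hence
\[
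|\nabla a|^2/a\le C\delta^2\Sigma,\qquad a|\nabla G|^2\le C\Sigma .
\]
Since $a\le1+6\delta$ and $0\le\p_t\vartheta\le C\omega$, we have $(1-a)\p_t\vartheta\ge-C\delta\tau g$. Since $0\le G\le C$, we have $G\,\ddb a\ge-C\delta\tau g$. So by (\ref{super}) we may take $\cE=C\delta\Sigma$. For $u$ as in the statement, (\ref{boch}) becomes
\[
\Box|\nabla u|^2\le C_4\delta\,\Sigma\,|\nabla u|^2 .
\]
For small $\delta$, the function $\Psi=2-3C_4\delta W$ satisfies $1\le\Psi\le3$ and $\Box\Psi\ge C_4\delta\,\Sigma\,\Psi$. Both $\Sigma$ and $|\nabla u|$ are bounded on $D\times[0,t_*]$. So the maximum principle gives $|\nabla u|^2\le\Psi\sup|\nabla u(0)|_\omega^2$, which proves (\ref{lip}) on $[0,t_*]$.

In particular $|\nabla f|^2\le\frac34\delta^2$ on $[0,t_*]$. By continuity, the assumption $|\nabla f|\le\delta$ holds as long as the solution exists.

It remains to continue the solution, using bounds which may depend on $D$. By (\ref{schw}), $\Box\log\tau\le C_D\Sigma$. So $\log\tau+C_DW$ is a subsolution and $\tau$ is bounded. By Lemma \ref{c0}, $g$ stays uniformly equivalent to $\omega$. The Krylov-Safonov estimate, applied in the rescaled charts to the equation for $h/\rho(x)^2$, shows that $G$ is uniformly H\"older continuous. Then (R) and the Schauder estimates bound $\varphi/\rho^2$ in $\Cb$. Hence the solution exists up to time $S$.
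\end{proof}

\subsection{Local estimates and passage to the limit}

Once a cut-off is available, the Schwarz lemma can be localized in the usual way.

\begin{lem}\label{locschw}
Let $g(t)$, $t_0\le t\le t_1$, solve $\p_tg=-\Ric(g)+\kappa g$, with $\kappa\ge0$, near the closed $K_0$-neighborhood of a compact set $\Gamma$. Suppose that there are a $K_0$-cut-off $w$ for $\Gamma$ and a smooth function $\Phi$ with
\begin{equation}\label{Phi}
0\le\Phi\le K_0,\qquad(\p_t-\Delta)\Phi\ge\tau .
\end{equation}
Then $(t-t_0)\tau\le C$ on $\Gamma$. If $g(t_0)=\omega$, then $\tau\le C$ on $\Gamma$. Here $C$ depends only on $n$, $K_0$, $t_1-t_0$ and an upper bound $B\ge0$ for the bisectional curvature of $\omega$ on that neighborhood.
\end{lem}

\begin{proof}
Let $\Box=\p_t-\Delta$. By (\ref{schw}), the function $Y=\tau e^{-(B+1)\Phi}$ satisfies $\Box Y\le-cY^2$. On the compact set $\{w\ge\frac12\}$ put $\xi=(w-\frac12)^2$. At a positive maximum of $(t-t_0)\xi Y$,
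\[
0\le\xi Y+(t-t_0)\Big(\xi\,\Box Y+Y\Box\xi+2Y\frac{|\nabla\xi|^2}{\xi}\Big)\le CY-c(t-t_0)\xi Y^2 .
\]
So $(t-t_0)\xi Y\le C$. For the second statement, omit the factor $t-t_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
Fix $\delta$ and $\eps$ so that Lemma \ref{grad} holds. We will let $R_0\to\infty$. By (\ref{boxphi}), the function $\Phi=\varphi+2nt$ satisfies $0\le\Phi\le C$ and $\Box\Phi\ge a\tau$.

Given a compact set $\Gamma$, take $\eta,\eta^\pm$ from Theorem \ref{cut} with a small parameter $\delta_1$. For $R_0$ large, $a=1$ on any given compact neighborhood of their supports. Let $w\in\rho\,\Cb$ solve $\Box w=0$ with $w(0)=\eta$. By Lemma \ref{grad}, $|\nabla w|^2\le3$. By the maximum principle,
\[
\eta^--\delta_1(1+\Phi)\le w\le\eta^++\delta_1(1+\Phi).
\]
Choose $\delta_1$, independent of $\Gamma$ and $R_0$, so that this gives $|w-\eta|\le\frac14$. Then, in the region where $a=1$, $w$ is a $K_0$-cut-off for $\Gamma$, with $K_0$ independent of $\Gamma$ and $R_0$.

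By Lemmas \ref{locschw} and \ref{c0}, $g$ is equivalent to $\omega$ on $\Gamma\times[0,S]$, uniformly as $R_0\to\infty$. For a K\"ahler-Ricci flow which is uniformly equivalent to its fixed smooth initial metric on a ball, all derivatives are bounded on smaller balls (\cite{SW1}, \cite{SW2}). So a subsequence converges smoothly on compact sets to a solution of (\ref{nkrf}) on $M\times[0,S]$. Its volume form is comparable to $\Omega$ by Lemma \ref{c0}. For each $\Gamma$, the functions $w$ subconverge by the Schauder estimates to a $K_0$-cut-off for the limit.
\end{proof}

\section{Weak solutions}

In this section $\Box=\p_t-\Delta$. Fix $T'<T$. By (\ref{hyp}), we have $-C\omega\le\chi\le C\omega$ and $c\,\omega\le\theta_t\le C\omega$ for $0\le t\le T'$.

\subsection{Comparison and uniqueness}

A smooth function $\varphi$ with $\theta_t+\ddb\varphi>0$ is a subsolution of (\ref{maf}) if $\p_t\varphi$ is at most the right hand side. Supersolutions are defined by the opposite inequality.

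\begin{lem}\label{comp}
Let $s,\gamma\ge0$ and $t_1+s\le T'$. Let $\varphi$ be a bounded subsolution on $M\times(t_0,t_1]$ and $\psi$ a bounded supersolution on $M\times[t_0+s,t_1+s]$. Suppose that for every compact set $\Gamma$,
\[
\limsup_{t\downarrow t_0}\ \sup_\Gamma\big(\varphi(t)-\psi(t_0+s)\big)\le\gamma .
\]
Then $\varphi(t)\le\psi(t+s)+\gamma+Cs$, where $C$ depends only on $n,A,T,T'$, $\sup|\varphi|$ and $\sup|\psi|$.
\end{lem}

\begin{proof}
There is $C_0$ such that $\eps\theta_t+s\chi\ge\frac12c\,\eps\omega$ whenever $\eps\ge C_0s$. We may assume that $C_0s<1$. Take $\eps\in(C_0s,1)$ and put $L=1+\sup|\varphi|+\sup|\psi|$. Given $x\in M$, apply Theorem \ref{cut} with $\Gamma=\{x\}$ and $L\delta\le c\,\eps/4$. Set
\[
\tilde\varphi=(1-\eps)\varphi+L(\eta^--1)-C_1\eps(t-t_0).
\]
Then
\[
\theta_{t+s}+\ddb\tilde\varphi\ge(1-\eps)(\theta_t+\ddb\varphi)+\tfrac14c\,\eps\omega .
\]
By the concavity of $\log\det$, for $C_1$ large we have
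\[
\p_t\tilde\varphi<\log\frac{(\theta_{t+s}+\ddb\tilde\varphi)^n}{\Omega}.
\]
So $\tilde\varphi(t)-\psi(t+s)$ cannot attain its supremum at a time $t>t_0$. This difference is negative outside the compact support of $\eta^-$. On that support, its upper limit as $t\downarrow t_0$ is at most $\gamma+C\eps$. Hence it is at most $\gamma+C\eps$ everywhere. Evaluate at $x$ and let $\eps\downarrow C_0s$.
\end{proof}

Let $\psi$ be a bounded smooth solution on $M\times[s,T']$. Choose $\lambda\ge1$ such that $\chi+\lambda\theta_t\ge\omega$ for all $t\le T'$. For $0<t-s\le1/\lambda$ and $C$ large, the function
\[
\big(1-\lambda(t-s)\big)\psi(s)+n(t-s)\log(t-s)-C(t-s)
\]
is a subsolution, because its K\"ahler form is at least $(t-s)\omega$. So Lemma \ref{comp} gives
\begin{equation}\label{low}
\psi(t)\ge\psi(s)+n(t-s)\log(t-s)-C(t-s),
\end{equation}
where $C$ depends on $\psi$ only through $\sup|\psi|$.

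\begin{lem}\label{uniq}
There is at most one solution as in Theorem \ref{weak}.
\end{lem}

\begin{proof}
Let $\varphi$ and $\psi$ be two solutions. Letting $s\to0$ in (\ref{low}) gives $\psi(t)\ge\varphi_0-\gamma(t)$, where $\gamma(t)\to0$ as $t\to0$. This holds almost everywhere, hence everywhere, since $\psi(t)$ is continuous and $\varphi_0$ is quasi-plurisubharmonic. By Hartogs' lemma, for every compact $\Gamma$ and small $s>0$,
\[
\limsup_{t\to0}\ \sup_\Gamma\big(\varphi(t)-\psi(s)\big)\le\sup_\Gamma\big(\varphi_0-\psi(s)\big)\le\gamma(s).
\]
Lemma \ref{comp} gives $\varphi(t)\le\psi(t+s)+\gamma(s)+Cs$. Letting $s\to0$, we get $\varphi\le\psi$. By symmetry, $\varphi=\psi$.
\end{proof}

\subsection{Estimates from a bound on the potential}

If $\varphi$ solves (\ref{maf}), then $\p_t\varphi\ge-n\log(\tau/n)$ by the arithmetic-geometric mean inequality. Hence
\begin{equation}\label{getPhi}
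\Box\varphi=\p_t\varphi-n+\tr_g\theta_t\ge\tfrac12c\,\tau-C .
\end{equation}
So a bounded solution provides a function $\Phi$ as in (\ref{Phi}), namely a multiple of $\varphi+\sup|\varphi|+Ct$.

\begin{lem}\label{mp}
Let $g(t)$ be a K\"ahler-Ricci flow on $M\times[t_0,t_1]$ admitting a function $\Phi$ as in (\ref{Phi}). Let $Y$ be smooth and bounded above, with $Y(t_0)\le0$ and $\Box Y\le0$ wherever $Y>0$. Then $Y\le0$.
\end{lem}

\begin{proof}
Suppose $\sup Y=3\gamma>0$, and choose $(x,t)$ with $Y(x,t)>\frac52\gamma$. Take $\eta^-$ for $\Gamma=\{x\}$ with $\delta$ small. The function $Y+\gamma(\eta^--2\delta\Phi)$ exceeds $3\gamma$ at $(x,t)$. It is at most $3\gamma$ outside the support of $\eta^-$, and also where $Y\le0$. So it has a maximum at a point with $t>t_0$ and $Y>0$. But $\Box$ of this function is at most $-\gamma\delta\tau<0$ there, a contradiction.
\end{proof}

The next proposition upgrades cut-offs with an uncontrolled constant to cut-offs with a uniform one.

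\begin{prop}\label{unif}
Let $g(t)$ be a K\"ahler-Ricci flow on $M\times[t_0,t_0+s_0]$, where $s_0\le1$. Suppose that it admits a function $\Phi$ as in (\ref{Phi}), and that it has $K_1$-cut-offs for some $K_1$. Then at time $t_0+s_0$,
\[
d_\omega\le C(1+d_g),\qquad\tau\le C_\Gamma\ \text{ on every compact set }\Gamma .
\]
Here $C$ depends only on $n,K,A,K_0,s_0$, and $C_\Gamma$ depends also on $\omega$ and $\Gamma$. Neither depends on $K_1$.
\end{prop}

\begin{proof}
Write $s=t-t_0$. Take $\eta,\eta^\pm$ for $\Gamma$, with $\delta=s_0/(16+8K_0)$. Let $u$ be the solution of
\[
\Box u=\eta,\qquad u(t_0)=0,
\]
obtained as the limit of Dirichlet solutions on an exhaustion of $M$. Then $0\le u\le s$. Lemma \ref{mp} gives
\[
s\eta^--\delta(s+\Phi)\le u\le s\eta^++\delta(s+\Phi),
\]
and so $|u-s\eta|\le s_0/8$. By (\ref{boch}),
\begin{equation}\label{gu}
\Box|\nabla u|^2\le|\nabla\eta|^2+|\nabla u|^2-\tfrac12|\nabla^2u|^2 .
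\end{equation}

We first check that $|\nabla u|$ is bounded. In this paragraph the constants $C',C''$ may depend on the flow and on $\eta$. Let $w$ be a $K_1$-cut-off for an arbitrary compact set, and put $\xi=(w-\frac12)^2$ on $\{w\ge\frac12\}$. The Hessian term in (\ref{gu}) absorbs the cross term in the product rule, so $\Box(\xi|\nabla u|^2)\le C'(1+|\nabla u|^2)$. Also $\Box u^2\le2-2|\nabla u|^2$. The maximum principle for $\xi|\nabla u|^2+C'u^2$ on the compact set $\{w\ge\frac12\}$ gives $\xi|\nabla u|^2\le C''$, where $C''$ does not depend on $w$. So $|\nabla u|$ is bounded on $M\times[t_0,t_0+s_0]$.

Since $|\nabla\eta|^2\le\tau$, the inequality (\ref{gu}) shows that $e^{-s}|\nabla u|^2-\Phi$ is a subsolution. Lemma \ref{mp} now gives the uniform bound $|\nabla u|^2\le eK_0$.

For $s\ge s_0/2$ we have $|u/s-\eta|\le\frac14$ and $\Box(u/s)=(\eta-u/s)/s$. Thus on this time interval $u/s$ is a cut-off for $\Gamma$, with a constant depending only on $n,K,A,K_0,s_0$. The proposition follows from (\ref{dist}) and Lemma \ref{locschw}.
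\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{main}]
For the flow in Proposition \ref{smooth}, the function $\varphi(t)=\int_0^t\log(\omega(s)^n/\Omega)\,ds$ is a bounded solution of (\ref{maf}) with $\varphi(0)=0$, and $\omega(t)=\theta_t+\ddb\varphi$. By Lemma \ref{comp}, the solutions for different values of $T'$ agree where both are defined. So they define a flow on $[0,T)$. It is complete by (\ref{dist}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{weak}]
In view of Lemma \ref{uniq}, it suffices to construct the solution on $(0,T']$.

We first approximate $\varphi_0$. Let $L=\sup|\varphi_0|$, and let $\Gamma_j$, $j\ge4$, be an exhaustion of $M$ by compact sets. Take $\eta^-_j$ for $\Gamma_j$, with $(4L+8)\delta\le1/j$. By \cite[Theorem 2]{BK}, on a relatively compact open set a bounded $\omega$-plurisubharmonic function is a decreasing limit of smooth $(1+\eps_k)\omega$-plurisubharmonic functions, where $\eps_k\to0$. So near the support of $\eta_j^-$ there is a smooth function $\psi_j$ with
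\[
\ddb\psi_j\ge-(1+1/j)\,\omega,\qquad|\psi_j|\le L+1,\qquad\|\psi_j-\varphi_0\|_{L^1(\Gamma_j)}\le1/j .
\]
Let $\varphi_{0,j}$ be a regularized maximum of $(1-3/j)\psi_j+(4L+8)(\eta_j^--1)$ and the constant $-2L-4$. The constant is the larger of the two where $\eta_j^-=0$, and the smaller on $\Gamma_j$. So $\varphi_{0,j}$ extends to a smooth function on $M$ which is constant outside a compact set. These functions are uniformly bounded, they converge to $\varphi_0$ in $L^1_{loc}$, and $\omega_j=\omega+\ddb\varphi_{0,j}>0$.

Fix $T''\in(T',T)$. The volume form $\Omega_j=e^{-\varphi_{0,j}/T''}\Omega$ satisfies $\Ric(\Omega_j)\le\omega_j/T''$. Since $\omega_j=\omega$ outside a compact set, $\omega_j$ and a multiple of $\Omega_j$ satisfy (\ref{hyp}), with $T''$ in place of $T$ and with constants depending on $j$. Let $\omega_j(t)$ be the flow on $[0,T']$ given by Proposition \ref{smooth}. It has cut-offs. Its potential
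\[
\varphi_j(t)=\varphi_{0,j}+\int_0^t\log\frac{\omega_j(s)^n}{\Omega}\,ds
\]
solves (\ref{maf}), and both $\varphi_j$ and $\p_t\varphi_j$ are bounded.

We now derive bounds independent of $j$, and drop the index. Comparison with affine functions of $t$ gives $|\varphi|\le C$. Thanks to Lemma \ref{mp}, the volume form can be estimated as on a compact manifold (\cite{CTZ}, \cite{SoT}). From $\Box\,\p_t\varphi=\tr_g\chi$ we get
\begin{equation}\label{tphi}
\Box(t\,\p_t\varphi-\varphi-nt)=-\tau\le0,
\end{equation}
so $\p_t\varphi\le C/t$. For $C_1$ large, as in (\ref{getPhi}),
\[
\Box(\p_t\varphi+C_1\varphi)\ge\tau-C\ge n\,e^{-\p_t\varphi/n}-C .
\]
Hence, for $C_2$ large, $n\log t-\p_t\varphi-C_1\varphi-C_2$ is a subsolution wherever it is positive. It is negative for small $t$. So $\p_t\varphi\ge n\log t-C$, and the first estimate in (\ref{est}) holds for every $j$.

By (\ref{getPhi}) and Proposition \ref{unif}, the second estimate in (\ref{est}) also holds for every $j$. Moreover, $\tau$ is bounded on compact subsets of $M\times(0,T']$, uniformly in $j$. So $\omega_j(t)$ is uniformly equivalent to $\omega$ on such subsets. By the interior estimates of \cite{SW1}, a subsequence of $\varphi_j$ converges smoothly on compact subsets of $M\times(0,T']$ to a bounded solution $\varphi$ of (\ref{maf}). The length of each fixed path converges, so (\ref{est}) passes to the limit.

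It remains to identify the initial value. Applying (\ref{low}) to $\varphi_j$ with $s=0$, we get $\varphi(t)\ge\varphi_0+nt\log t-Ct$ for small $t$. On the other hand, the inequality $\log x\le x-1$ gives $\p_t\varphi_j\le\Delta_\omega\varphi_j+C$. So for every test function $\xi\ge0$,
\[
\int_M\xi\,\varphi(t)\,\omega^n\le\int_M\xi\,\varphi_0\,\omega^n+C_\xi\,t .
\]
These two inequalities show that $\varphi(t)\to\varphi_0$ in $L^1_{loc}$.
\end{proof}

\section{Complete K\"ahler-Einstein metrics}

\begin{proof}[Proof of Corollary \ref{ke}]
It suffices to prove the last statement. Now $A^{-1}\omega\le\chi\le A\omega$, so (\ref{hyp}) holds with $T=\infty$, and $\theta_t$ is uniformly equivalent to $(1+t)\omega$. Let $\varphi$ be the solution with $\varphi(0)=0$. By Lemma \ref{comp} it lies between the functions $n\int_0^t\log(1+s)\,ds\pm Ct$. Therefore
\[
|\varphi-nt\log(1+t)|\le Ct .
\]
Besides (\ref{tphi}), we have
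\[
\Box\big((t+A)\p_t\varphi-\varphi-nt\big)=\tr_g(A\chi-\omega)\ge0,
\]
and $\p_t\varphi\ge0$ at $t=0$. So Lemma \ref{mp} gives
\begin{equation}\label{two}
-A\,\p_t\varphi\le t\,\p_t\varphi-\varphi-nt\le0 .
\end{equation}
In particular $\p_t\varphi\le n\log(1+t)+C$.

Put $\psi(t)=\varphi/t-n\log t$. By (\ref{two}), $|\p_t\psi|\le Ct^{-2}\log t$ for $t\ge2$. So $\psi(t)$ converges uniformly on $M$ to a bounded function $\psi_\infty$. Moreover,
\begin{equation}\label{lim}
\frac{\omega(t)}t=\frac\omega t+\chi+\ddb\psi,\qquad\log\frac{(\omega(t)/t)^n}{\Omega}=\psi+n+t\,\p_t\psi\longrightarrow\psi_\infty+n .
\end{equation}

For $\lambda\ge1$ and $\frac14\le t\le1$, consider the rescaled flows
\[
\lambda^{-1}\omega(\lambda t)=\lambda^{-1}\omega+t\chi+\ddb\varphi_\lambda,\qquad\varphi_\lambda(t)=\lambda^{-1}\varphi(\lambda t)-nt\log\lambda .
\]
The function $\varphi_\lambda$ solves (\ref{maf}) with $\theta_t$ replaced by $\lambda^{-1}\omega+t\chi\ge(4A)^{-1}\omega$. We have $|\varphi_\lambda|\le C$ and $\p_t\varphi_\lambda\le C$, independently of $\lambda$. As in (\ref{getPhi}), these flows satisfy (\ref{Phi}) with a uniform $K_0$. Each of them has cut-offs by Proposition \ref{smooth}.

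Proposition \ref{unif} now shows that for $\frac12\le t\le1$ the rescaled flows are equivalent to $\omega$ on every compact set, uniformly in $\lambda$, and that
\[
d_\omega\le C\big(1+d_{\lambda^{-1}\omega(\lambda)}\big).
\]
By \cite{SW1} and the uniform convergence of $\psi$, the metrics $\lambda^{-1}\omega(\lambda)$ converge smoothly on compact sets to the K\"ahler metric $\omega_{KE}=\chi+\ddb\psi_\infty$. The distance estimate passes to the limit, so $\omega_{KE}$ is complete. Finally, (\ref{lim}) gives $\omega_{KE}^n=e^{\psi_\infty+n}\Omega$, and hence
\[
\Ric(\omega_{KE})=-\chi-\ddb\psi_\infty=-\omega_{KE}. \qedhere
\]
\end{proof}

\end{document}
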